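\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[english]{babel}
\usepackage{fullpage}
\usepackage{hyperref}

\title[Context-free recognition in counting space]
{Context-free recognition in counting space $\log^{3/2} n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LOGCFL}{\mathsf{LOGCFL}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\ModS}{\mathsf{Mod}_m\mathsf{SPACE}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

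\begin{abstract}
We show that every context-free language, and more generally every language in $\LOGCFL$, is recognized by an unbounded-error probabilistic machine in polynomial time and space $O(\log^{3/2}n)$. In the same space, its characteristic function is the number of accepting paths minus the number of rejecting paths of a nondeterministic machine. Hence the space bound also holds for parity and for counting modulo any integer. For these models this lowers the bound $O(\log^2 n)$ of Lewis, Stearns and Hartmanis. The indices kept on the stack of the classical algorithm are replaced by a monomial in an exterior algebra, whose description grows like the square root of the depth of the recursion. Up to a factor $\sqrt{\log\log n}$, the modular bound extends to uniform circuits of logarithmic depth and unbounded fan-in when the modulus is prime.
\end{abstract}

\maketitle

\tableofcontents
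\parskip = 1 ex

\section{Introduction and motivations}

Context-free recognition is one of the oldest problems of space-bounded computation. Lewis, Stearns and Hartmanis \cite{lsh65} solved it in 1965 in deterministic space $O(\log^2 n)$, and the same bound holds for the class $\LOGCFL$ of languages that reduce in logarithmic space to a context-free one. Some context-free languages are complete for $\NL$ \cite{su75}, so a better deterministic bound would improve Savitch's theorem \cite{sa70}.

This obstacle is absent for machines that count their computation paths. Unbounded-error probabilistic machines, for instance, solve all of $\NL$ in logarithmic space. Counting in logarithmic space is captured by the determinant, and the position of $\LOGCFL$ with respect to the determinant is a question that goes back to \cite{co85}. To our knowledge, no bound $o(\log^2n)$ has been available for context-free recognition in probabilistic space or in parity space.

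We lower the exponent from $2$ to $3/2$. For $L\in\LOGCFL$ we construct a nondeterministic machine working in space $O(\log^{3/2}n)$ such that, on every input $x$,
$$
\#\{\text{accepting paths}\}-\#\{\text{rejecting paths}\}=\chi_L(x),
$$
with $\chi_L$ the characteristic function of $L$ (Theorem~\ref{main}). In particular
$$
\LOGCFL\subseteq\ModS(\log^{3/2}n)\qquad\text{for every } m\geq2 .
$$
For unbounded-error probabilistic machines we obtain this space bound together with polynomial time (Theorem~\ref{prob}). All the machines are uniform. We do not reach logarithmic space. Moreover the method depends on cancellations, and it gives no new bound for deterministic, nondeterministic or bounded-error space.

The classical algorithm is a recursion of depth $D=O(\log n)$ which holds indices of $t=O(\log n)$ bits at each level, for a total of $O(tD)$ bits. In our recursion a call takes no index as an argument. It applies to a register an operator that depends linearly on the answers for all indices at once, and the caller recovers the answer it needs by a commutator. No index has to be remembered during a call. The registers hold monomials in $3t$ exterior algebras, and their total degree grows by $O(t)$ at each level. A monomial of degree $E$ has a name of length $O(\sqrt{tE}+t)$, so that the space becomes
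$$
O\big(t\sqrt D+D\log t\big).
$$

Several ingredients come from earlier work. Multiplying by means of commutators on three registers is the idea of Ben-Or and Cleve \cite{bc92}. It underlies catalytic computation \cite{bckls14} and the recent algorithms for tree evaluation \cite{cm24,hpr26}, a particular problem in $\LOGCFL$. In tree evaluation a node has a value of $O(\log n)$ bits, whereas here a level has polynomially many values and these must be compressed. The compression rests on the locality of free fermion fields, a standard fact about vertex algebras \cite{ka98}. The resulting identity is close to the composition formulas for sums of squares. Subquadratic formulas were found by Hrube\v{s} \cite{hr24}, and formulas with exponent $\sqrt2$, whose size has the same square-root growth as our registers, are in \cite[\S5]{eth26}. We claim no novelty for identities of this kind and prove the one we need. Finally, the passage from counting to the characteristic function uses the isolation scheme of van Melkebeek and Prakriya \cite{mp19}.

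\subsubsection{Notation}
Logarithms are in base $2$, the length of the input $x$ is $n$, and $[A,B]=AB-BA$. A \emph{gap machine} is a nondeterministic Turing machine in which every path halts with an outcome $+1$, $-1$ or $0$. Its \emph{gap} is the sum of the outcomes of all paths, and to \emph{abort} is to halt with outcome $0$. The relation to the usual counting classes is recalled in Appendix~\ref{gap}. Uniform circuits are logspace-uniform. Throughout, $t\geq2$ is an even integer and the letters $o,p,q$ run over $Q=\{0,1\}^t$.

\section{A family of operators on a Fock space}

\subsection{General definitions}
Let $\Lambda$ be the exterior algebra over $\IZ$ on generators $\xi^a_r$, where $a\in\{0,1\}$ and $r$ is an odd integer of either sign. We give $\xi^a_r$ the degree $|r|$. Number the generators by $1,2,3,\dots$, assigning $4i-3,\dots,4i$ to $\xi^0_{2i-1},\xi^1_{2i-1},\xi^0_{1-2i},\xi^1_{1-2i}$. The products of distinct generators in increasing order, called \emph{monomials}, form a basis of $\Lambda$. There are finitely many in each degree.

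Write $\xi^a_r$ also for left multiplication by this generator, and $\partial^a_r$ for the corresponding contraction. Put
$$
\psi^a_r=\begin{cases}\xi^a_r & \text{if } r>0,\\ \partial^a_r & \text{if } r<0,\end{cases}
\qquad\qquad
\phi^a_r=\begin{cases}\partial^a_r & \text{if } r>0,\\ \xi^a_r & \text{if } r<0.\end{cases}
$$
These operators have degrees $r$ and $-r$ respectively, and satisfy the Clifford relation
\begin{equation}\label{cliff}
\phi^a_r\psi^b_s+\psi^b_s\phi^a_r=\delta_{ab}\,\delta_{rs}.
\end{equation}

Our Fock space is $\cf=\Lambda^{\otimes t}$. This is the ordinary tensor product of modules, so operators on different factors commute. Tensor products of monomials are again called monomials. For $p,q\in Q$ and an even integer $k$, define
\begin{equation}\label{fields}
\Psi^q_k=\sum_{r_1+\dots+r_t=k}\psi^{q_1}_{r_1}\otimes\dots\otimes\psi^{q_t}_{r_t},
\qquad
\Phi^p_k=\sum_{r_1+\dots+r_t=k}\phi^{p_1}_{r_1}\otimes\dots\otimes\phi^{p_t}_{r_t}.
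\end{equation}
On a given monomial only finitely many contractions are nonzero, and hence only finitely many terms of these sums are. Thus $\Psi^q_k$ and $\Phi^p_k$ are well defined operators of degrees $k$ and $-k$.

We write $\langle\sigma'|T|\sigma\rangle$ for the coefficient of the monomial $\sigma'$ in $T\sigma$. For the operators \eqref{fields} this coefficient is zero unless, in each tensor factor, $\sigma'$ differs from $\sigma$ by exactly one generator. These generators determine $r_1,\dots,r_t$. The coefficient is therefore $0$ or $\pm1$, and the sign is found by counting, in each factor, the generators which precede the one inserted or removed.

\subsection{The commutation identity}
For $\eps\in\{\pm1\}^{t-1}$ set
$$
k(\eps)=1+\eps_1+\dots+\eps_{t-1},\qquad \sgn(\eps)=\eps_1\cdots\eps_{t-1}.
$$
The integer $k(\eps)$ is even and $|k(\eps)|\leq t$.

\begin{prop}\label{ident}
For all $p,q\in Q$ one has, as operators on $\cf$,
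\begin{equation}\label{comm}
\sum_{\eps}\sgn(\eps)\,\big[\Phi^p_{k(\eps)},\Psi^q_{k(\eps)}\big]=\delta_{pq}.
\end{equation}
\end{prop}

\begin{proof}
Define $N^{ab}_{rs}=\phi^a_r\psi^b_s-\delta_{ab}\delta_{rs}$ if $r>0$, and $N^{ab}_{rs}=\phi^a_r\psi^b_s$ if $r<0$. Fix monomials $\sigma=\bigotimes_i\sigma_i$ and $\sigma'=\bigotimes_i\sigma'_i$, and put
$$
N_i=\sum_{r,s}\langle\sigma_i'|N^{p_iq_i}_{rs}|\sigma_i\rangle\,w^{-r}z^{s},
\qquad \delta_i=\delta_{p_iq_i}\,\delta_{\sigma_i\sigma_i'} .
$$
Each $N_i$ is a Laurent polynomial. Indeed, for $(a,r)\neq(b,s)$ the coefficient of $N^{ab}_{rs}$ vanishes unless $\sigma_i$ and $\sigma_i'$ differ exactly by the generators $\xi^a_r$ and $\xi^b_s$. Moreover $N^{aa}_{rr}=\pm\xi^a_r\partial^a_r$ kills $\sigma_i$ unless $\xi^a_r$ occurs in it.

Let $u=z/w$ and consider the formal series
$$
P_+=u+u^3+u^5+\cdots,\qquad P_-=-u^{-1}-u^{-3}-u^{-5}-\cdots .
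$$
Both satisfy $(u^{-1}-u)P_\pm=1$. The generating series of $\langle\sigma_i'|\phi^{p_i}_r\psi^{q_i}_s|\sigma_i\rangle$ is $N_i+\delta_iP_+$. By \eqref{cliff}, that of $\langle\sigma_i'|\psi^{q_i}_s\phi^{p_i}_r|\sigma_i\rangle$ is $-(N_i+\delta_iP_-)$. As $t$ is even, we get
\begin{align*}
\sum_{k,k'}\langle\sigma'|[\Phi^p_k,\Psi^q_{k'}]|\sigma\rangle\,w^{-k}z^{k'}
&=\prod_{i=1}^t(N_i+\delta_iP_+)-\prod_{i=1}^t(N_i+\delta_iP_-)\\
&=\sum_{J\subseteq\{1,\dots,t\}}\big(P_+^{|J|}-P_-^{|J|}\big)\prod_{i\in J}\delta_i\prod_{i\notin J}N_i .
\end{align*}
Multiply by the Laurent polynomial $(u^{-1}-u)^{t-1}$. This kills every term with $|J|<t$, and the right-hand side becomes
$$
\delta_{pq}\,\delta_{\sigma\sigma'}\,(P_+-P_-)=\delta_{pq}\,\delta_{\sigma\sigma'}\sum_{r\text{ odd}}u^r .
$$
Since $(u^{-1}-u)^{t-1}=\sum_\eps\sgn(\eps)\,u^{1-k(\eps)}$, comparing the coefficients of $w^{-1}z$ gives \eqref{comm}.
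\end{proof}

\begin{rema}
A single anticommutator would do the work of \eqref{comm} in a Clifford module with one generator for each $q\in Q$. Its monomials would need $2^t$ bits. The sum in \eqref{comm} involves only $t$ different values of $k$, and remembering one of them costs $O(\log t)$ bits.
\end{rema}

\subsection{Short names for monomials}
Take a monomial of $\Lambda$ whose generators have numbers $\nu_1<\dots<\nu_m$, and set $\nu_0=0$. Its \emph{name} is the list of the differences $\nu_i-\nu_{i-1}$, each written in binary and followed by a comma, with a semicolon at the end. The name of a tensor product of monomials is the concatenation of the names of the factors.

\begin{lemm}\label{names}
A monomial of $\cf^{\otimes3}$ of degree at most $E$ has a name of length at most $14\sqrt{3tE}+3t$.
\end{lemm}

\begin{proof}
Consider first a monomial of $\Lambda$ of degree $d$ with $m\geq1$ generators, and let $g_j=\nu_{m-j+1}-\nu_{m-j}$. The generator with number $\nu$ has degree at least $\nu/4$, so $\sum_jj\,g_j=\sum_i\nu_i\leq4d$. Put $\rho=\sqrt{12d}$. The inequality of arithmetic and geometric means, together with $m!\geq(m/3)^m$, gives
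$$
1\leq\prod_{j=1}^m g_j\leq\frac{(4d/m)^m}{m!}\leq\Big(\frac{\rho}{m}\Big)^{2m}.
$$
Hence $m\leq\rho$ and $\sum_j\log g_j\leq2m\log(\rho/m)\leq2\rho$. The name has length at most
$$
\sum_j(\log g_j+2)+1\leq4\rho+1\leq14\sqrt d+1 .
$$
The last bound also holds for $m=0$. Summing over the $3t$ factors and applying the Cauchy--Schwarz inequality proves the lemma.
\end{proof}

One can test whether a string is a name, compute the degree of the monomial, and compute a coefficient of \eqref{fields} from two names and from $k$ and $p$ or $q$. Each of these tasks amounts to scanning the lists while keeping a few partial sums. It takes polynomial time and linear space in the length of the data.

\section{Bilinear recursions}

\subsection{The recursion as a double commutator}
We allow a commuting indeterminate $y$, which will record weights in \S\ref{isol}.

\begin{defi}
A \emph{bilinear recursion} of width $t$ and depth $D\geq1$ consists of a vector $f^{(0)}\in\{0,1\}^Q$ and of coefficients $c_l(o,p,q)$, for $1\leq l\leq D$, each of the form $c\,y^w$ with integers $0\leq c<2^t$ and $w\geq0$. It defines vectors $f^{(l)}\in\IZ[y]^Q$ by
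\begin{equation}\label{rec}
f^{(l)}_o=\sum_{p,q}c_l(o,p,q)\,f^{(l-1)}_p f^{(l-1)}_q .
\end{equation}
\end{defi}

We work on $\cf^{\otimes3}[y]$ and call the three copies of $\cf$ \emph{registers}, labelled by $\alpha\in\IZ/3\IZ$. An additional subscript $\alpha$ means that an operator acts on register $\alpha$. For even integers $k,k',k''$ put
\begin{align}
T^{(l)}_{\alpha,k}&=\sum_o f^{(l)}_o\,\Psi^o_{\alpha,k},\label{top}\\
C^{(l)}_{\alpha,k,k',k''}&=\sum_{o,p,q}c_l(o,p,q)\,\Psi^o_{\alpha,k}\,\Phi^p_{\alpha+1,k'}\,\Phi^q_{\alpha+2,k''}.\label{cop}
\end{align}
With $y$ in degree zero, these operators have degrees $k$ and $k-k'-k''$.

\begin{prop}\label{double}
For $1\leq l\leq D$ one has
\begin{equation}\label{dc}
T^{(l)}_{\alpha,k}=\sum_{\eps',\eps''}\sgn(\eps')\sgn(\eps'')\,\big(CXY-XCY-YCX+YXC\big),
\end{equation}
where, with $k'=k(\eps')$ and $k''=k(\eps'')$,
$$
C=C^{(l)}_{\alpha,k,k',k''},\qquad X=T^{(l-1)}_{\alpha+1,k'},\qquad Y=T^{(l-1)}_{\alpha+2,k''}.
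$$
\end{prop}

\begin{proof}
The expression in parentheses is $[[C,X],Y]$. Operators on different registers commute, so it equals
$$
\sum_{o,p,q}c_l(o,p,q)\,\Psi^o_{\alpha,k}\,[\Phi^p_{\alpha+1,k'},X]\,[\Phi^q_{\alpha+2,k''},Y].
$$
By Proposition~\ref{ident}, the signed sum over $\eps'$ turns the first commutator into the scalar $f^{(l-1)}_p$. The signed sum over $\eps''$ turns the second into $f^{(l-1)}_q$. Now apply \eqref{rec}.
\end{proof}

\subsection{Evaluation by a gap machine}
A machine is given access to a bilinear recursion through a deterministic subroutine which returns any requested $f^{(0)}_o$ or $c_l(o,p,q)$.

\begin{theo}\label{eval}
There is a gap machine which, given $t$, $D$, an index $o_*\in Q$, an integer $W\geq0$ and access to a bilinear recursion, has as gap the coefficient of $y^W$ in $f^{(D)}_{o_*}$. Apart from the space of the subroutine, it uses space
$$
S=O\big(t\sqrt D+D\log t+\log(W+2)\big).
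$$
Each path makes fewer than $2^{D+1}$ calls to the subroutine and $2^DS^{O(1)}$ other steps.
\end{theo}

\begin{proof}
The machine holds a global state $\pm y^w\sigma$, with $\sigma$ a monomial of $\cf^{\otimes3}$. We say that a procedure \emph{applies} an operator $T$ if, for every initial state $v$, the final states of its non-aborted paths add up to $Tv$. Running two procedures in succession applies the product of their operators. A nondeterministic choice between them applies the sum.

To apply $C^{(l)}_{\alpha,k,k',k''}$, guess $o,p,q$ and obtain $c_l(o,p,q)=c\,y^{w'}$. Guess a $t$-bit integer and abort unless it is less than $c$. Then guess a monomial $\sigma'$ of degree $\deg\sigma+k-k'-k''$, and compute the coefficient of $\sigma'$ in $\Psi^o_{\alpha,k}\Phi^p_{\alpha+1,k'}\Phi^q_{\alpha+2,k''}\sigma$. Abort if it is $0$. Otherwise multiply the sign of the state by it, add $w'$ to $w$, replace $\sigma$ by $\sigma'$, and erase the guesses. The operator $T^{(0)}_{\alpha,k}$ is applied in the same way from \eqref{top}. We call these two operations \emph{elementary}.

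To apply $T^{(l)}_{\alpha,k}$ for $l\geq1$, guess $\eps'$, $\eps''$ and one of the four products in \eqref{dc}, and update the sign accordingly. Retain only $k'$, $k''$ and the choice of the product. Then apply its three factors from right to left: $C$ by an elementary operation, $X$ and $Y$ by recursive calls. By induction and Proposition~\ref{double}, this applies $T^{(l)}_{\alpha,k}$.

The machine starts from the state $1\otimes1\otimes1$ and applies $T^{(D)}_{0,t}$. On the monomial $1$ only the terms of $\Psi^o_t$ with all $r_i>0$ act nontrivially, and then all $r_i$ equal $1$. Therefore
$$
T^{(D)}_{0,t}(1\otimes1\otimes1)=\sum_o f^{(D)}_o\,\tau_o,\qquad
\tau_o=(\xi^{o_1}_1\otimes\dots\otimes\xi^{o_t}_1)\otimes1\otimes1 .
$$
The outcome is $\pm1$ if the final state is $\pm y^W\tau_{o_*}$, and $0$ otherwise. The monomials $\tau_o$ are distinct, so the gap is the required coefficient. Since $w$ never decreases, we may abort as soon as it would exceed $W$.

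Every call has $|k|\leq t$. We claim that a call of $T^{(l)}_{\alpha,k}$ which starts in degree $d$ only meets monomials of degree at most $d+3t(l+1)$, and ends in degree $d+k$ unless it aborts. This is clear for $l=0$. For $l\geq1$, the three factors change the degree by $k-k'-k''$, $k'$ and $k''$ on every path. These changes add up to $k$, and the sum of any subset of them is at most $3t$. Thus each factor starts and ends in degree at most $d+3t$, and the claim follows by induction.

All monomials that occur therefore have degree at most $3t(D+1)$. By Lemma~\ref{names} their names have length at most $42t\sqrt{D+1}+3t$. A monomial is guessed by guessing a string of at most this length, and aborting unless it is the name of a monomial of the right degree. Each monomial is then guessed exactly once. An elementary operation makes no recursive call, so the state and the work space of the current elementary operation take $O(t\sqrt D+\log(W+2))$ bits. Each of the at most $D+1$ pending calls stores $\alpha,k,k',k''$, the chosen product and a position in it, in $O(\log t)$ bits. The level $l$ is a single global counter. This gives the space bound.

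Finally, along one path the calls form a binary tree of height at most $D$, with at most one elementary operation at each node. This gives the bounds on subroutine calls and on time.
\end{proof}

\section{Context-free languages}

\subsection{From circuits to bilinear recursions}
We use the following theorem of Venkateswaran \cite{ve91}. A language is in $\LOGCFL$ if and only if it is decided by a uniform family of Boolean circuits of polynomial size and depth $O(\log n)$, whose leaves are literals or constants and whose other gates are OR gates of unbounded fan-in and AND gates of fan-in two.

Fix $L\in\LOGCFL$, such a family, and an input $x$. Name the gates by elements of $Q$, with $t=O(\log n)$, and let $o_*$ be the output gate. Let $D=b^2=O(\log n)$ be a positive square which is at least the depth. Let $R\subseteq Q^3$ consist of the triples
\begin{itemize}
\item $(o,p,q)$, where $o$ is an AND gate with first input $p$ and second input $q$;
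\item $(o,p,p)$, where $o$ is an OR gate and $p$ is one of its inputs;
\item $(o,o,o)$, where $o$ is a leaf.
\end{itemize}
Let $f^{(0)}_o$ be $1$ if $o$ is a leaf which is true on $x$, and $0$ otherwise. For nonnegative integer weights $w_l(p,q)$ consider the bilinear recursion
\begin{equation}\label{sac}
f^{(l)}_o=\sum_{p,q\,:\,(o,p,q)\in R}y^{w_l(p,q)}f^{(l-1)}_pf^{(l-1)}_q .
\end{equation}
Membership in $R$ and the entries of $f^{(0)}$ are computable in logarithmic space.

\begin{lemm}\label{nonzero}
For any weights, $f^{(D)}_{o_*}\neq0$ if and only if $x\in L$.
\end{lemm}

\begin{proof}
All the polynomials have nonnegative coefficients, so nothing cancels in \eqref{sac}. By induction on $l$, the polynomial $f^{(l)}_o$ is zero if the gate $o$ is false on $x$, and it is nonzero if $o$ is true and has depth at most $l$.
\end{proof}

\subsection{Probabilistic recognition}

\begin{theo}\label{prob}
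For every $L\in\LOGCFL$ there is a probabilistic Turing machine, running in polynomial time and space $O(\log^{3/2}n)$, which accepts $x$ with probability greater than $1/2$ if $x\in L$, and with probability exactly $1/2$ otherwise.
\end{theo}

\begin{proof}
Take all weights to be zero. By Lemma~\ref{nonzero}, $f^{(D)}_{o_*}$ is an integer which is positive if $x\in L$ and zero otherwise. By Theorem~\ref{eval} with $W=0$ and $t,D=O(\log n)$, it is the gap of a machine running in polynomial time and space $O(\log^{3/2}n)$. Apply Lemma~\ref{convert}(iii).
\end{proof}

\subsection{Isolating weights}\label{isol}
The integer in the last proof may be divisible by any given modulus. We now choose weights for which some coefficient of $f^{(D)}_{o_*}$ equals $1$. Random weights were used for this purpose in \cite{gw96}. We follow the combination of hashing and shifting of \cite{mp19}, which needs few bits, and give the argument in the form suited to \eqref{sac}.

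Let $P$ be the least prime with $P\geq b\,16^t$, and let $\Gamma=2P$. We read a pair $z=(p,q)$ as an integer in $[0,4^t)$. A \emph{seed} is a sequence $h=(h_0,\dots,h_{b-1})$ of functions
$$
h_i(z)=(a_iz+a'_i)\bmod P\ \in\{0,\dots,P-1\},\qquad 0\leq a_i,a_i'<P .
$$
It defines the weights
\begin{equation}\label{weights}
w_{ib+j}(z)=\Gamma^{j-1}h_i(z),\qquad 0\leq i<b,\quad1\leq j\leq b .
\end{equation}

\begin{prop}\label{seed}
If $x\in L$, there are a seed $h$ and an integer $0\leq W<2^D\Gamma^b$ such that the coefficient of $y^W$ in $f^{(D)}_{o_*}$ is $1$.
\end{prop}

\begin{proof}
Whether $f^{(l)}_o$ vanishes does not depend on the weights. At each level we consider only the indices for which it does not, and the pairs of such indices. Let $\mu_l(o)$ be the least exponent occurring in $f^{(l)}_o$, and write $\mu_l(z)=\mu_l(p)+\mu_l(q)$ for $z=(p,q)$. Then
$$
\mu_l(o)=\min_{z\,:\,(o,z)\in R}\big(w_l(z)+\mu_{l-1}(z)\big).
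$$
Call level $l$ \emph{separated} if the function $z\mapsto w_l(z)+\mu_{l-1}(z)$ is injective. If all levels are separated, then by induction the lowest coefficient of every nonzero $f^{(l)}_o$ is $1$. Each weight is less than $\Gamma^b$, so we may then take $W=\mu_D(o_*)<2^D\Gamma^b$.

Suppose that $h_0,\dots,h_{i-1}$ have been fixed. We find $h_i$ for which the levels $ib+1,\dots,ib+b$ are separated. Define $\nu_0=\mu_{ib}$ and
$$
\nu_j(o)=\min_{z\,:\,(o,z)\in R}\nu_{j-1}(z),
$$
with the same convention for pairs. These numbers do not depend on $h_i$. For every choice of $h_i$,
\begin{equation}\label{close}
0\leq\mu_{ib+j}(o)-\nu_j(o)<\tfrac12\Gamma^j\qquad(0\leq j\leq b).
\end{equation}
Indeed this holds for $j=0$. If it holds for $j-1$, the difference at step $j$ is nonnegative and less than $\Gamma^{j-1}+(P-1)\Gamma^{j-1}=\frac12\Gamma^j$.

If two pairs $z\neq z'$ violate injectivity at level $ib+j$, then \eqref{weights} and \eqref{close} give
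$$
\Big|\,h_i(z)-h_i(z')+\frac{\nu_{j-1}(z)-\nu_{j-1}(z')}{\Gamma^{j-1}}\,\Big|<1 .
$$
This confines $h_i(z)-h_i(z')$ to a set of at most two integers, and the set does not depend on $h_i$. For uniformly random $a_i,a_i'$ the values $h_i(z)$ and $h_i(z')$ are uniform and independent, so this event has probability at most $2/P$. There are $b$ levels and fewer than $16^t/2$ sets $\{z,z'\}$. The probability of some violation is thus less than $b\,16^t/P\leq1$, and a suitable $h_i$ exists.
\end{proof}

\subsection{The characteristic function}

\begin{theo}\label{main}
For every $L\in\LOGCFL$, the characteristic function $\chi_L$ is the gap of a machine running in space $O(\log^{3/2}n)$.
\end{theo}

\begin{proof}
For a seed $h$ and $0\leq W<2^D\Gamma^b$, let $G(x,h,W)$ be the coefficient of $y^W$ in $f^{(D)}_{o_*}$. We have $\log P=O(\log n)$ and $b=O(\sqrt{\log n})$. Hence $P$ can be found in logarithmic space, the pair $(h,W)$ has $O(\log^{3/2}n)$ bits, and the weights \eqref{weights} are computable from $h$ in space $O(\log^{3/2}n)$. By Theorem~\ref{eval}, $G$ is the gap of a machine running in this space. By Lemma~\ref{thresh}, so is
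$$
1-\prod_{h,W}\big(1-G(x,h,W)\big).
$$
If $x\notin L$, all factors equal $1$ by Lemma~\ref{nonzero}. If $x\in L$, some factor is $0$ by Proposition~\ref{seed}. The expression therefore equals $\chi_L(x)$.
\end{proof}

\begin{coro}
For every $m\geq2$ one has $\LOGCFL\subseteq\ModS(\log^{3/2}n)$. In particular, every context-free language is recognized in parity space $O(\log^{3/2}n)$.
\end{coro}

\begin{proof}
Combine Theorem~\ref{main} with Lemma~\ref{convert}(ii).
\end{proof}

\begin{rema}
It matters that $y$ is a scalar, so that one counter serves all levels of the recursion. Making the weight part of the index $o$ would raise $t$ to the order of $\log^{3/2}n$ and bring the space back to $\log^2n$. Note also that the machine of Theorem~\ref{main} runs through all seeds, and takes time $2^{O(\log^{3/2}n)}$.
\end{rema}

\section{Circuits with unbounded fan-in}

Fix a prime $m$. The class $\AC^1[m]$ consists of the languages decided by uniform circuits of polynomial size and depth $O(\log n)$, with NOT gates and with AND, OR and $\mathrm{MOD}_m$ gates of unbounded fan-in. A $\mathrm{MOD}_m$ gate is true when the number of its true inputs is not divisible by $m$. This class contains $\AC^1$ and hence $\LOGCFL$. We reduce it to a bilinear recursion by the polynomial approximation of Razborov and Smolensky \cite{ra87,sm87}, which was applied to circuits of logarithmic depth in \cite{agm17}.

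\begin{theo}
For every prime $m$,
$$
\AC^1[m]\subseteq\ModS\big(\log^{3/2}n\,\sqrt{\log\log n}\,\big).
$$
\end{theo}

\begin{proof}
Let $L\in\AC^1[m]$. We may assume that the circuit has no AND gates. Number its gates, including the leaves, by $1,\dots,s$. Let $I(g)$ be the set of inputs of the gate $g$, and let $u^*\in\{0,1\}^s$ be the vector of the values of the gates on $x$. Take the least $\kappa$ with $m^\kappa>2s^2$. A field $\IF$ of order $m^\kappa$, with $\IF_m$-linear coordinates $\theta_1,\dots,\theta_\kappa$, can be constructed in logarithmic space.

For $\lambda\in\IF$ attach to each gate $g$ the following list of affine forms on $\IF_m^s$, where $a$ runs over $\IF_m\setminus\{0\}$ and $1\leq j\leq\kappa$:
$$
\begin{array}{ll}
1-u^*_g & \text{if $g$ is a leaf},\\[3pt]
u_{g'} & \text{if $g$ is the negation of $g'$},\\[3pt]
1-a\sum_{g'\in I(g)}u_{g'} & \text{if $g$ is a $\mathrm{MOD}_m$ gate},\\[3pt]
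1-a\,\theta_j\big(\sum_{g'\in I(g)}u_{g'}\lambda^{g'}\big)\qquad & \text{if $g$ is an OR gate}.
\end{array}
$$
Pad the lists with the constant $1$ to a common length $M=O(\log n)$ which is a power of two, and denote them by $\ell_{g,1},\dots,\ell_{g,M}$. Define $U_\lambda:\IF_m^s\to\IF_m^s$ by
$$
U_\lambda(u)_g=1-\prod_{i=1}^M\ell_{g,i}(u).
$$
Call $\lambda$ \emph{good} if $\sum_{g'\in I(g)}u^*_{g'}\lambda^{g'}\neq0$ for every true OR gate $g$. Each such sum is a nonzero polynomial in $\lambda$ of degree at most $s$. At most $s^2$ elements fail to be good, and this is less than half of $\IF$. Since $\prod_{a\neq0}(1-aX)=1-X^{m-1}$, one has $U_\lambda(u^*)=u^*$ for good $\lambda$. The coordinate $U_\lambda(u)_g$ depends only on the coordinates in $I(g)$. So if $H$ is the depth of the circuit, then $U_\lambda^{H+1}(0)=u^*$ for good $\lambda$.

One application of $U_\lambda$ takes $\log M+2$ levels of a bilinear recursion over $\IF_m$. To see this, use the indices $(g,i)$ and one more index whose value is always $1$, and keep $u_g$ at $(g,1)$. The first level puts $\ell_{g,i}(u)$ at $(g,i)$. Each of the next $\log M$ levels puts at $(g,i)$, for $i\leq M/2$, the product of the values at $(g,2i-1)$ and $(g,2i)$. The last level replaces the value $v$ at $(g,1)$ by $1-v$. Terms of degree less than two are made quadratic by means of the constant index, and unused coordinates are set to zero.

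Lifting the coefficients to $\{0,\dots,m-1\}$, we get a bilinear recursion with $t=O(\log n)$ and $D=O(\log n\log\log n)$, whose data are computable from $x$ and $\lambda$ in logarithmic space. Its value $G(x,\lambda)$ at the output gate is congruent to $\chi_L(x)$ modulo $m$ for good $\lambda$. For all other $\lambda$ it is still congruent to $0$ or $1$, because $U_\lambda$ preserves $\{0,1\}^s$. By Theorem~\ref{eval}, $G$ is the gap of a machine running in space $O(\log^{3/2}n\,\sqrt{\log\log n})$.

Apply Lemma~\ref{thresh} to the family $G(x,\lambda)$, with $r$ the least integer greater than $|\IF|/2$. Modulo $m$, the only subset $J$ that can contribute to \eqref{sym} is $\{\lambda: G(x,\lambda)\equiv1\}$. It has at least $r$ elements exactly when $x\in L$. The resulting gap is thus congruent to $\chi_L(x)$, and Lemma~\ref{convert}(ii) finishes the proof.
\end{proof}

\appendix

\section{Gap machines}\label{gap}

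We collect the standard facts on counting that were used above; see \cite{ffk94,arz99}. Machines have a read-only input tape, halt on every path, and branch in at most two ways at each step. Space bounds $S\geq\log n$ are constructible up to a constant factor. A language $L$ is in $\ModS(S)$ if there is a nondeterministic machine running in space $O(S)$ whose number of accepting paths is divisible by $m$ exactly on the inputs outside $L$. Parity space is the case $m=2$.

\begin{lemm}\label{thresh}
Let $G(x,i)$ be the gap of a machine running in space $O(S)$, where $i$ ranges over a set $I$ of strings of length $O(S)$ that can be enumerated in space $O(S)$. For an integer $r\leq|I|$ computable in that space, the function
\begin{equation}\label{sym}
\sum_{J\subseteq I,\ |J|\geq r}\ \prod_{i\in J}G(x,i)\prod_{i\notin J}\big(1-G(x,i)\big)
\end{equation}
is the gap of a machine running in space $O(S)$. For $r=1$ it equals $1-\prod_i(1-G(x,i))$.
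\end{lemm}

\begin{proof}
Keep a sign, initially $+1$, and a counter, initially $0$. For each $i$ in turn choose one of three branches. In the first, run the machine for $G(x,i)$, multiply the sign by its outcome, and increase the counter. In the second, run that machine and multiply the sign by the opposite of its outcome. In the third, do nothing. An outcome $0$ aborts the path. At the end return the sign if the counter is at least $r$, and $0$ otherwise. The gap is \eqref{sym}. The last assertion holds because the sum over all $J\subseteq I$ is $1$.
\end{proof}

\begin{lemm}\label{convert}
Let $G$ be the gap of a machine running in space $O(S)$.
\begin{itemize}
\item[(i)] $G$ is the number of accepting paths minus the number of rejecting paths of a nondeterministic machine running in space $O(S)$.
\item[(ii)] If $G\equiv\chi_L$ modulo $m$, then $L\in\ModS(S)$.
\item[(iii)] If the running time is at most a polynomial $T=T(n)$, there is a probabilistic machine, running in polynomial time and space $O(S)$, whose acceptance probability is $\frac12+2^{-T-1}G(x)$.
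\end{itemize}
\end{lemm}

\begin{proof}
For (i), accept on outcome $+1$, reject on outcome $-1$, and split into one accepting and one rejecting path on outcome $0$. For (ii), replace the outcomes $+1$, $-1$ and $0$ by $1$, $m-1$ and $0$ accepting paths respectively. For (iii), make the choices with fair coins and count them. When the simulation halts after $j$ tosses, toss $T-j$ further coins. If all of these show heads and the outcome is nonzero, answer according to its sign. Otherwise answer by one more fair coin. Each path of the gap machine then adds $2^{-T-1}$ times its outcome to the acceptance probability $\frac12$.
\end{proof}

\end{document}
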